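\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Nonlinear connections on surfaces]{The non-Abelian X-ray transform for nonlinear connections on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a non-trapping surface with strictly convex boundary, a nonlinear (Ehresmann) connection and a nonlinear Higgs field are determined up to gauge by their transport along geodesics, provided they are real analytic in the fibre variable. They need only be smooth on the surface, they may be of any size, and the fibre may be infinite dimensional. In particular the non-Abelian X-ray transform is injective for every Banach--Lie group. We also show that analyticity cannot be relaxed to any Gevrey class of order greater than one, so that injectivity fails for groups of smooth diffeomorphisms.
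\end{abstract}

\maketitle

\section{Introduction}

Suppose that each point $x$ of a domain $M$ carries a vector field $\Phi(x)$ on a state space $F$. A particle crosses $M$ along a curve $\gamma$, and its internal state evolves by the nonlinear equation
\[\dot z+\Phi(\gamma(t))(z)=0.\]
An observer at the boundary records how the states at the two ends of $\gamma$ are related. Does this determine $\Phi$? For linear vector fields on $F=\C^n$ this is the injectivity problem for the non-Abelian X-ray transform. We study it for arbitrary vector fields, with $\gamma$ running over the geodesics of a surface. The answer turns out to depend on the regularity in the state variable $z$.

\subsection{Statement of results}
Let $(M,g)$ be a smooth compact connected oriented surface with strictly convex boundary, and let $SM$ be its unit tangent bundle. We assume that $M$ is \emph{non-trapping}: the geodesic $\gamma_{x,v}$ with initial vector $(x,v)\in SM$ leaves $M$ at a finite time $\tau(x,v)$. Conjugate points are allowed. If there are none, $M$ is called \emph{simple}. We write $\partial_+SM$ for the set of unit vectors over $\partial M$ that point inwards or are tangent.

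Let $F$ be a connected real analytic manifold, modelled on $\R^n$ or on any real Banach space. A \emph{nonlinear pair} $(A,\Phi)$ consists of a 1-form $A$ and a function $\Phi$ on $M$, both with values in the vector fields on $F$. Thus $A$ is an Ehresmann connection on $M\times F$. We put $\A(x,v)=A_x(v)+\Phi(x)$ and consider along each geodesic the equation
\begin{equation}\label{eq:ode}
\dot z+\A(\gamma(t),\dot\gamma(t))(z)=0.
\end{equation}
We always assume that every solution exists along the whole geodesic, which is automatic for compact $F$. The \emph{non-Abelian X-ray transform} of the pair is
\[C_{A,\Phi}:\partial_+SM\to\mathrm{Diff}(F),\qquad C_{A,\Phi}(x,v):z(\tau(x,v))\mapsto z(0).\]

A \emph{gauge transformation} is a smooth family $u(x)$, $x\in M$, of diffeomorphisms of $F$ with $u|_{\partial M}=\id$. Writing $D$ for the derivative in $z$ and $d$ for the derivative in $x$, it acts by
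\[(A,\Phi)\cdot u=\big((Du)^{-1}(du+A\circ u),\ (Du)^{-1}(\Phi\circ u)\big).\]
This is a change of the unknown in \eqref{eq:ode}, and it does not alter $C_{A,\Phi}$.

We call a pair or a gauge transformation \emph{$F$-analytic} if it is smooth in $x$ and real analytic in $z$, locally uniformly in $x$ (see Definition \ref{def:analytic}). Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $(M,g)$ be a non-trapping surface with strictly convex boundary, and let $(A,\Phi)$ and $(B,\Psi)$ be $F$-analytic nonlinear pairs. If
\[C_{A,\Phi}=C_{B,\Psi},\]
then $(A,\Phi)\cdot u=(B,\Psi)$ for an $F$-analytic gauge transformation $u$.
\end{Theorem}

When $A=B=0$ we get $du=0$, so $u=\id$ and $\Phi=\Psi$. The opening question therefore has a positive answer for every analytic nonlinearity.

Principal connections are the special case in which $F$ is a group and the vector fields are right invariant. Since $F$ may be infinite dimensional, we obtain:

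\begin{Corollary}\label{cor:banach}
Let $(M,g)$ be as in Theorem \ref{thm:main} and let $G$ be a Banach--Lie group with Lie algebra $\g$. Two smooth $\g$-valued pairs with the same non-Abelian X-ray transform differ by a smooth gauge transformation $u:M\to G$ with $u|_{\partial M}=e$.
\end{Corollary}

No analyticity is needed in $x$, and one might expect the same for $z$. This is false, even on the Euclidean disc.

\begin{Theorem}\label{thm:counter}
Let $(M,g)$ be as in Theorem \ref{thm:main}, let $2\le\dim F<\infty$ and let $\sigma>1$. There are smooth nonlinear connections $A$ and $B$, of Gevrey class $\sigma$ in $z$, such that
\[C_{A,0}=C_{B,0}\]
and no smooth gauge transformation takes $A$ to $B$. They can be chosen arbitrarily small in $C^\infty$, with compact support in any given nonempty open subset of $M\times F$.
\end{Theorem}

Thus injectivity extends from finite dimensional Lie groups to all Banach--Lie groups, but not to Fr\'echet--Lie groups such as $\mathrm{Diff}(S^2)$.

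The main step in the proof of Theorem \ref{thm:main} is the construction of \emph{nonlinear holomorphic integrating factors} (Theorem \ref{thm:hif}). These are local changes of the variable $z$ that depend holomorphically on the direction $v$ and turn \eqref{eq:ode} into $\dot z=0$. They move $z$ off the real axis, which is why analyticity is needed. They convert the conjugacy between the two systems into a family of scalar first integrals of the geodesic flow. To these we apply a recent theorem of Stefanov \cite{St} on the local injectivity of the scalar X-ray transform. Theorem \ref{thm:counter} comes from the failure of unique continuation for the Cauchy--Riemann operator of a nonlinear connection.

Our results have two limitations. They leave open the case of smooth pairs with $\dim F=1$. They are also two dimensional: the method gives nothing for $\dim M\ge3$, and in particular nothing on the boundary rigidity problem for smooth simple manifolds in those dimensions.

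\subsection{Motivation}
The linear transform models a state that responds linearly to the medium, such as the spin of a neutron in a magnetic field; see \cite{No19} for this and other applications. Saturable absorption, intensity dependent polarization and reactions between transported species lead instead to equations of the form \eqref{eq:ode}. Linearizing in $z$ does not reduce such a problem to the linear theory. Unless there is a common equilibrium, the solution about which one linearizes depends on the geodesic. The linearized attenuation is then a general function on $SM$, and such attenuations are not determined by their scattering data.

A second reason is structural. Results for matrix groups use Fredholm theory or a unitary structure, and it is natural to ask which features of the structure group matter. Our results show that neither is needed, and that some restriction on the group is nevertheless unavoidable.

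\subsection{Comparison with existing literature}
In the Euclidean plane the matrix problem was studied by Novikov \cite{No02}, and Eskin \cite{E} solved it for compactly supported pairs. On simple surfaces, Salo and Uhlmann \cite{SU} treated scalar attenuations, and Paternain, Salo and Uhlmann \cite{PSU12} treated unitary pairs. The closest earlier result, and our starting point, is due to Paternain and Salo \cite{PS}. Using a factorization theorem for loop groups, they proved injectivity on simple surfaces for $GL(n,\C)$, and then for all finite dimensional Lie groups. Bohr and Paternain \cite{BP} used that work and the Nash--Moser theorem to construct global matrix holomorphic integrating factors. Eptaminitakis and Grebnev \cite{EG} have recently treated simple asymptotically hyperbolic surfaces. All these results concern finite dimensional groups.

For $\dim M\ge3$, matrix pairs are determined on manifolds that carry a strictly convex function \cite{PSUZ}, by the local method of Uhlmann and Vasy \cite{UV}. That method does not apply to surfaces. There, Stefanov's preprint \cite{St} proves local injectivity of the unattenuated transform for smooth metrics, as well as lens rigidity and tensor tomography on non-trapping surfaces with strictly convex boundary. We use only its local statement for functions, which for the Euclidean metric goes back to Strichartz \cite{Str}.

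Several of our tools have well known origins. The use of holomorphic integrating factors to prove that a conjugacy is independent of $v$ comes from \cite{No02,E,SU}, and the layer stripping follows \cite{UV,PSUZ}. The iteration in Section \ref{sec:hif} is a scheme of Moser's type \cite{Mo}, close in spirit to \cite{BP} and to Webster's proof of the Newlander--Nirenberg theorem \cite{We}. Lemma \ref{lem:cohen} adapts Cohen's example of non-uniqueness in the Cauchy problem; see \cite[Section 13.6]{Ho}.

\section{Preliminaries}

\subsection{The circle bundle}
We refer to \cite{PSU23} for this material. Let $X$ be the geodesic vector field and $\varphi_t$ its flow. The exit time $\tau$ is continuous on $SM$. It is smooth away from the set $\partial_0SM$ of unit vectors tangent to $\partial M$. The scattering relation $\alpha$, which exchanges the two ends of each orbit, is a smooth involution of $\partial SM$ that fixes $\partial_0SM$ pointwise.

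In an isothermal coordinate $\zeta=x_1+ix_2$ we have $g=e^{2\lambda}|d\zeta|^2$. Let $\theta$ be the angle from $\partial_{x_1}$ to $v$, and let $\mu=e^{i\theta}$. Then
\[X=e^{-\lambda}\big(\mu\,\partial+\mu^{-1}\bar\partial+i(\mu\,\partial\lambda-\mu^{-1}\bar\partial\lambda)\,\partial_\theta\big).\]
A function on $SM$, possibly with values in a complex Banach space, has a Fourier series $\sum_k u_k$ in $\theta$. We write $\Omega_k$ for the functions of pure mode $k$, and $\Omega_{\ge l}$ for those with $u_k=0$ for all $k<l$. We have $X=\eta_++\eta_-$ with $\eta_\pm:\Omega_k\to\Omega_{k\pm1}$.

Elements of $\Omega_{\ge0}$ are called \emph{holomorphic in $v$}. A continuous function is holomorphic in $v$ exactly when it extends holomorphically to $|\mu|<1$ on each fibre. The extension has the same supremum norm.

We shall use three known results.

\begin{Theorem}[\cite{St}]\label{thm:stefanov}
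Let $p$ be a strictly convex boundary point of a smooth Riemannian surface, and let $f$ be a smooth function near $p$. Suppose that $f$ integrates to zero over all geodesics that lie in some neighbourhood of $p$ and have both ends on the boundary. Then $f=0$ near $p$.
\end{Theorem}

\begin{Theorem}[{\cite[Section 3]{BP}}]\label{thm:bp}
On a simple surface $N$ there is a linear map $R:\Omega_{\ge-1}\to\Omega_{\ge0}$, acting on smooth scalar functions, with $XR=\id$. It is tame: for some integer $d_0\ge0$ and all integers $s\ge0$,
\[\|Rf\|_{H^s(SN)}\le C_s\|f\|_{H^{s+d_0}(SN)}.\]
\end{Theorem}

\begin{Theorem}\label{thm:known}
Let $M$ be a non-trapping surface with strictly convex boundary.
\begin{enumerate}
\item[(a)] A function on $SM$ that is constant along orbits and smooth on $\partial SM$ is smooth on $SM$ {\rm(\cite{PU}, \cite[Section 5.1]{PSU23})}.
\item[(b)] There is a smooth function on $M$ with positive definite Hessian {\rm(\cite{BGL}, \cite[Lemma 2.2]{PSUZ})}.
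\end{enumerate}
\end{Theorem}

\subsection{Families of analytic maps}
Let $E$ be the complexification of the model space of $F$, and let $E_r$ be its open ball of radius $r$. Let $\cO_r$ be the Banach space of bounded holomorphic maps $E_r\to E$ with the supremum norm.

\begin{Definition}\label{def:analytic}
A family of maps or vector fields on $F$, parametrized by a finite dimensional manifold $P$, is \emph{$F$-analytic} if the following holds for each $(p,z_0)\in P\times F$. In analytic charts, the source chart being centred at $z_0$, the family is given by an element of $C^\infty(P',\cO_r)$ for some $r>0$ and some neighbourhood $P'$ of $p$.
\end{Definition}

Let $N$ be a closed coordinate disc. We write $\|\cdot\|_{k,r}$ for the norm of $C^k(SN,\cO_r)$, and we omit $r$ when it is clear. The interpolation inequality
\begin{equation}\label{eq:interp}
\|a\|_j\le C_k\|a\|_0^{1-j/k}\|a\|_k^{j/k},\qquad 0\le j\le k,
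\end{equation}
follows from the scalar one by applying linear functionals.

\begin{Lemma}\label{lem:comp}
Let $0<\delta\le1$ and $r'=r-2\delta>0$. If $\|a\|_{0,r'}\le\delta$, then
\begin{align}
\|b\circ(\id+a)-b\|_{0,r'}&\le\delta^{-1}\|b\|_{0,r}\|a\|_{0,r'},\label{eq:c1}\\
\|b\circ(\id+a)\|_{k,r'}&\le C_k\delta^{-k}\big(\|b\|_{k,r}+\|b\|_{0,r}\|a\|_{k,r'}\big).\label{eq:c2}
\end{align}
If $\|a\|_{0,r}\le\delta$, then
\begin{equation}\label{eq:c3}
\|(\id+Da)^{-1}b\|_{k,r'}\le C_k\big(\|b\|_{k,r'}+\delta^{-1}\|b\|_{0,r'}\|a\|_{k,r}\big).
\end{equation}
If in addition $a\in\Omega_{\ge0}$ and $b\in\Omega_{\ge l}$, then $b\circ(\id+a)$ and $(\id+Da)^{-1}b$, respectively, belong to $\Omega_{\ge l}$. This last statement holds on each fibre separately and needs only continuity.
\end{Lemma}

\begin{proof}
Cauchy's estimates give $\|D^jb\|\le C_j\delta^{-j}\|b\|_{0,r}$ on $E_{r-\delta}$, with $C_1=1$. This proves \eqref{eq:c1}. By the chain rule, a derivative of order $k$ of $b\circ(\id+a)$ is a sum of terms bounded by
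\[C\delta^{-j}\|b\|_{k_0}\|a\|_{k_1}\cdots\|a\|_{k_j},\qquad k_0+\dots+k_j=k,\quad j\le k.\]
Now \eqref{eq:interp} and $\|a\|_0\le1$ give \eqref{eq:c2}. The proof of \eqref{eq:c3} is the same, since $\|Da\|\le1/2$ on $E_{r'}$.

Taylor and Neumann series show that both operations are holomorphic maps of $(a,b)$ between the Banach spaces involved. They are linear in $b$, so after multiplying $b$ by $\mu^{-l}$ we may assume $l=0$. The last statement follows by applying the operations to the holomorphic extensions of $a$ and $b$ to $|\mu|<1$.
\end{proof}

We also need inverses. Let $\psi=\id+a$ with $\|a\|_{0,r}\le r/100$. Then $c\mapsto-a\circ(\id+c)$ is a contraction of the closed ball of radius $r/100$ in $\cO_{r/2}$. Its fixed point gives a map $\psi^{-1}=\id+c$ with $\psi\circ\psi^{-1}=\id$ on $E_{r/2}$. It is smooth on $SN$ if $\psi$ is, by the implicit function theorem. It is holomorphic in $v$ if $\psi$ is, being a uniform limit of iterates with that property.

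\section{The conjugacy}\label{sec:conj}

Let $\A$ and $\B$ come from two $F$-analytic pairs. For $(x,v)\in SM$, let $U_\A(x,v)$ be the diffeomorphism $z(\tau(x,v))\mapsto z(0)$ defined by \eqref{eq:ode} along $\gamma_{x,v}$. Define $U_\B$ in the same way, and set
\[U:=U_\A\circ U_\B^{-1}.\]

\begin{Lemma}\label{lem:conj}
Each $U(x,v)$ is an analytic diffeomorphism of $F$. Near any point of $SM\times F$, the family $U$ is given in charts by a continuous map into some $\cO_r$, which is smooth away from $\partial_0SM$. There it satisfies
\begin{equation}\label{eq:conj}
XU+\A\circ U=(DU)\,\B.
\end{equation}
If $C_{A,\Phi}=C_{B,\Psi}$, then $U=\id$ on $\partial SM$.
\end{Lemma}

\begin{proof}
With $t=s\tau(x,v)$, equation \eqref{eq:ode} becomes an equation on $0\le s\le1$ with coefficient $\tau\,\A(\varphi_{s\tau}(x,v))$. In charts this coefficient is a continuous $\cO_r$-valued function of $(s,x,v)$, and it is smooth where $\tau$ is smooth. Cover a given trajectory by finitely many charts, and divide $[0,1]$ into short intervals. On each interval Picard iteration converges in a space $\cO_{r'}$, with the same dependence on $(x,v)$. Composing the resulting maps gives the stated regularity for $U_\A^{\pm1}$ and $U_\B^{\pm1}$, and hence for $U^{\pm1}$.

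By construction $U$ takes solutions for $\B$ to solutions for $\A$, which is \eqref{eq:conj}. It equals $\id$ where $\tau=0$, and it equals $C_{A,\Phi}\circ C_{B,\Psi}^{-1}$ on $\partial_+SM$.
\end{proof}

To prove Theorem \ref{thm:main} we must show that $U$ does not depend on $v$.

\section{Nonlinear holomorphic integrating factors}\label{sec:hif}

Under a substitution $z=\psi(x,v)(w)$, equation \eqref{eq:ode} keeps its form, with $\A$ replaced by
\[\A\cdot\psi:=(D\psi)^{-1}(X\psi+\A\circ\psi).\]
We have $\A\cdot(\phi\circ\psi)=(\A\cdot\phi)\cdot\psi$. The aim of this section is to achieve $\A\cdot\psi=0$ locally, with $\psi$ holomorphic in $v$.

\begin{Theorem}\label{thm:hif}
Let $O$ be a neighbourhood of an interior point $p$ of a smooth surface, and let $\A\in C^\infty(SO,\cO_{r_*})\cap\Omega_{\ge-1}$. Let $0<r<r_*\le1$ and $0<\varepsilon<r_*-r$. Then there are a neighbourhood $O'$ of $p$ and a map $\psi\in C^\infty(SO',\cO_r)$, holomorphic in $v$, such that
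\[X\psi+\A\circ\psi=0,\qquad \sup_{SO'}\|\psi-\id\|_{\cO_r}\le\varepsilon.\]
\end{Theorem}

Choose an isothermal coordinate with $\zeta(p)=0$ and $\lambda(p)=0$. Let $N$ be a coordinate disc about $p$ that is small enough to be simple. We first put Theorem \ref{thm:bp} in a form that applies to any Banach space.

\begin{Lemma}\label{lem:T}
There are an integer $d\ge0$ and linear operators $T_t:\Omega_{\ge-1}\to\Omega_{\ge0}$, $t\ge1$, acting on smooth functions on $SN$ with values in any complex Banach space, such that
\[\|T_tf\|_{k+1}\le C_kt^d\|f\|_k\quad(k\ge0),\qquad \|f-XT_tf\|_0\le C_kt^{3-k}\|f\|_k\quad(k\ge4).\]
The constants do not depend on the Banach space.
\end{Lemma}

\begin{proof}
Extend $f$ in the variable $x$ to a torus containing $N$, using Seeley's extension operator. This operator is bounded on every $C^k$, also for vector valued functions, and it preserves $\Omega_{\ge-1}$. We can then expand
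\[f=\sum_{n\in\Z^3,\ n_3\ge-1}e_n\hat f(n),\qquad e_n=e^{i(n_1x_1+n_2x_2+n_3\theta)},\]
with $\|\hat f(n)\|\le C_k\langle n\rangle^{-k}\|f\|_k$. Put $T_tf=\sum_{|n|\le t}(Re_n)\hat f(n)$. Theorem \ref{thm:bp} and Sobolev embedding give $\|Re_n\|_{k+1}\le C_k\langle n\rangle^{k+d_0+3}$. The first estimate follows with $d=d_0+6$. The second holds because $f-XT_tf$ is the sum of the terms with $|n|>t$.
\end{proof}

Next we solve the problem on all of $N$ for small attenuations. Set
\[m=2d+4,\qquad k_*=3m+4.\]

\begin{Proposition}\label{prop:small}
Let $0<r<r_0\le1$ and $0<\varepsilon<r_0-r$. Suppose that $\A_0\in C^\infty(SN,\cO_{r_0})\cap\Omega_{\ge-1}$ and that $\|\A_0\|_{k_*,r_0}$ is small enough. Then there is $\psi\in C^\infty(SN,\cO_r)\cap\Omega_{\ge0}$ with $X\psi+\A_0\circ\psi=0$ and $\|\psi-\id\|_{0,r}\le\varepsilon$.
\end{Proposition}

\begin{proof}
Let $\delta_j=2^{-j-2}(r_0-r)$ and $r_{j+1}=r_j-2\delta_j$, so that $r_j=r+4\delta_j$. Let $t_{j+1}=t_j^{3/2}$, where $t_0$ is large. Define recursively
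\[a_j=-T_{t_j}\A_j,\qquad \A_{j+1}=\A_j\cdot(\id+a_j).\]
Norms of objects with index $j$ are taken in $\cO_{r_j}$. Put $\epsilon_j=\|\A_j\|_0$.

\emph{One step.} Suppose that $\A_j\in\Omega_{\ge-1}$ and $\epsilon_j\le t_j^{-m}$. If $t_0$ is large, independently of $j$, then
\begin{equation}\label{eq:aj}
\|a_j\|_1\le Ct_j^{d-m}\le\varepsilon\delta_j.
\end{equation}
By Lemma \ref{lem:comp}, $\A_{j+1}$ is defined and belongs to $\Omega_{\ge-1}$. We have
\begin{align*}
(\id+Da_j)\A_{j+1}&=Xa_j+\A_j\circ(\id+a_j)\\
&=(\A_j-XT_{t_j}\A_j)+\big(\A_j\circ(\id+a_j)-\A_j\big).
\end{align*}
Apply Lemmas \ref{lem:comp} and \ref{lem:T} to the first line and to the second. For $k\ge4$ this gives, respectively,
\begin{align*}
\|\A_{j+1}\|_k&\le C_k\delta_j^{-k-1}t_j^d\|\A_j\|_k,\\
\epsilon_{j+1}&\le C_k\delta_j^{-1}t_j^d\epsilon_j^2+C_kt_j^{3-k}\|\A_j\|_k.
\end{align*}
For each fixed $k$ we have $C_k\delta_j^{-k-1}\le t_j$ for all large $j$. We choose $t_0\ge2$ so large that for $k=k_*$ this holds for all $j$. Whenever it holds,
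\begin{equation}\label{eq:step}
\|\A_{j+1}\|_k\le t_j^{d+1}\|\A_j\|_k,\qquad \epsilon_{j+1}\le t_j^{d+1}\epsilon_j^2+t_j^{4-k}\|\A_j\|_k.
\end{equation}

\emph{The induction.} Assume $\|\A_0\|_{k_*}\le t_0^{-m}$. We claim that for all $j$,
\[\epsilon_j\le t_j^{-m},\qquad \|\A_j\|_{k_*}\le t_j^m.\]
Indeed, if this holds for $j$, then \eqref{eq:step} and $d+2=m/2$ give
\[\|\A_{j+1}\|_{k_*}\le t_j^{m+d+1}\le t_{j+1}^m,\qquad \epsilon_{j+1}\le t_j^{d+1-2m}+t_j^{-2m}\le t_j^{d+2-2m}=t_{j+1}^{-m}.\]

\emph{Higher norms.} For every $k\ge4$, the first inequality in \eqref{eq:step} shows that $t_j^{-m}\|\A_j\|_k$ is eventually non-increasing. Hence $\|\A_j\|_k=O(t_j^m)$ for all $k$, with an exponent independent of $k$. Suppose that $\epsilon_j=O(t_j^{-l})$ for some $l\ge m$. The second inequality in \eqref{eq:step}, with $k$ large, gives
\[\epsilon_{j+1}=O(t_j^{d+1-2l})=O(t_{j+1}^{-l-2/3}).\]
Therefore $\epsilon_j=O(t_j^{-l})$ for all $l$. By \eqref{eq:interp} and Lemma \ref{lem:T}, the same decay holds for $\|\A_j\|_k$ and $\|a_j\|_k$, for every $k$.

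\emph{Convergence.} Let $\psi_0=\id$ and $\psi_{j+1}=\psi_j\circ(\id+a_j)$. These maps are holomorphic in $v$, and \eqref{eq:aj} gives
\[\|\psi_j-\id\|_0\le\sum_{i<j}\|a_i\|_0\le\varepsilon.\]
By \eqref{eq:c2}, $\|\psi_{j+1}\|_k\le C_k\delta_j^{-k}(\|\psi_j\|_k+\|a_j\|_k)$. So $\|\psi_j\|_k$ grows at most like $e^{C_kj^2}$, and in particular it is $O(t_j)$. By \eqref{eq:c1}, $\|\psi_{j+1}-\psi_j\|_{0,r}=O(t_j^{-l})$ for all $l$. Now \eqref{eq:interp} shows that $\psi_j$ converges in $C^\infty(SN,\cO_r)$. Its limit $\psi$ solves the equation, because
\[X\psi_j+\A_0\circ\psi_j=(D\psi_j)\A_j=O(\delta_j^{-1}\epsilon_j)\quad\text{on }E_r.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hif}]
We may decrease $\varepsilon$. Fix radii $r+\varepsilon<r_0<r'<r_*$. We claim that for each $n\ge0$ there is a smooth $\cO_{r'}$-valued map $\phi$, holomorphic in $v$ and equal to $\id$ over $p$, such that
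\begin{equation}\label{eq:formal}
X\phi+\A\circ\phi=O(|\zeta|^n).
\end{equation}
For $n=0$ take $\phi=\id$. Suppose that \eqref{eq:formal} holds. Its left side belongs to $\Omega_{\ge-1}$ by Lemma \ref{lem:comp}, and hence so does its Taylor term $e$ of degree $n$ in $(\zeta,\bar\zeta)$. Substituting $\zeta=(\zeta-\mu^2\bar\zeta)+\mu^2\bar\zeta$, we can write
\[\mu e=\sum_{l=0}^n(\zeta-\mu^2\bar\zeta)^{n-l}\,\bar\zeta^{\,l}\,c_l(\mu)\]
with $c_l$ smooth and holomorphic in $v$. Put
\[a=-\sum_{l=0}^n(\zeta-\mu^2\bar\zeta)^{n-l}\,\frac{\bar\zeta^{\,l+1}}{l+1}\,c_l(\mu).\]
The operator $\bar\partial+\mu^2\partial$ annihilates $\zeta-\mu^2\bar\zeta$, so $(\mu\partial+\mu^{-1}\bar\partial)a=-e$. As $a=O(|\zeta|^{n+1})$, the map $\phi+a$ satisfies \eqref{eq:formal} with $n+1$ in place of $n$. This proves the claim.

Take $n=k_*+1$. Near $p$, the attenuation $\A\cdot\phi$ takes values in $\cO_{r_0}$, belongs to $\Omega_{\ge-1}$ and is $O(|\zeta|^{k_*+1})$. Let $\chi\in C_c^\infty(\C)$ be equal to $1$ near $0$, and set
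\[\A_0=\chi(\zeta/h)\,(\A\cdot\phi).\]
Then $\|\A_0\|_{k_*,r_0}=O(h)$ as $h\to0$. For small $h$, Proposition \ref{prop:small} provides an integrating factor $\psi'$ for $\A_0$ with $\|\psi'-\id\|_{0,r}\le\varepsilon/2$. On a small neighbourhood of $p$, the map $\psi=\phi\circ\psi'$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We shall apply Theorem \ref{thm:stefanov} to infinitely many functions at once, so we need a neighbourhood that does not depend on the function.

\begin{Lemma}\label{lem:scalar}
Let $p$ be a strictly convex boundary point of a smooth surface $M'$, and let $O$ be a neighbourhood of $p$ in $M'$. There is a neighbourhood $O'\subset O$ of $p$ with the following properties.
\begin{enumerate}
\item[(a)] If $u\in C^\infty(SO,\C)$ vanishes over $O\cap\partial M'$ and $Xu\in\Omega_0$, then $u=0$ over $O'$.
\item[(b)] If $h\in C^\infty(SO,\C)$ is holomorphic in $v$ over $O\cap\partial M'$ and $Xh=0$, then $h$ is holomorphic in $v$ over $O'$.
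\end{enumerate}
\end{Lemma}

\begin{proof}
We may shrink $O$ so that it lies in a simple disc of an extension of $M'$, and so that $M'=\{\rho_0\le0\}$ there, where $d\rho_0\ne0$ and $\rho_0$ has positive definite Hessian. For small $\kappa>0$ the function $\rho=\rho_0-\kappa|x-p|^2$ has these two properties as well. For small $c>0$ the set $O'=\{x\in O:\rho(x)>-c\}$ is relatively compact in $O$. Along any geodesic through a point of $O'$, the function $\rho$ is strictly increasing in at least one time direction. In that direction the geodesic stays in $O'$ until it reaches $\partial M'$, which happens in finite time.

(a) Let $f=Xu$. By Theorem \ref{thm:stefanov}, $f$ vanishes near $O'\cap\partial M'$. Suppose that $O'\cap\supp f$ is nonempty. Then $\rho$ attains its maximum on this set at an interior point $q$ of $M'$. Following geodesics in the direction of increasing $\rho$, we see that $u=0$ over $\{\rho\ge\rho(q)\}$. Hence $f$ integrates to zero over the short chords of the strictly convex surface $\{\rho\le\rho(q)\}$ near $q$. By Theorem \ref{thm:stefanov} and the choice of $q$, $f$ vanishes near $q$ on both sides of the level curve. This is a contradiction. So $f=0$ in $O'$, and then $u=0$ over $O'$.

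(b) The even and odd parts of $h$ in $v$ also satisfy the hypotheses, so we treat them separately. If $h$ is odd, let $u=\sum_{k\le-1}h_k$. Then $u$ vanishes over the boundary and $Xu=\eta_+h_{-1}\in\Omega_0$. By (a), $u=0$ over $O'$.

Now let $h$ be even. Since $\mu^{-1}X\mu\in\Omega_{-1}\oplus\Omega_1$, Theorem \ref{thm:bp} gives $b\in\Omega_{\ge0}$ with $Xb=-\mu^{-1}X\mu$, and we may replace $b$ by its even part. Then $\mu e^bh$ is an odd first integral that is holomorphic in $v$ over the boundary. By the odd case it belongs to $\Omega_{\ge1}$ over $O'$. Multiplying by $\mu^{-1}e^{-b}$ gives $h\in\Omega_{\ge0}$ there.
\end{proof}

We return to the conjugacy $U$ of Section \ref{sec:conj}.

\begin{Proposition}\label{prop:local}
Let $p\in M$. If $p\in\partial M$, let $M'=M$. Otherwise let $M'$ be a smooth closed domain, defined near $p$, that has $p$ as a strictly convex boundary point. If $U$ is independent of $v$ over $\partial M'$ near $p$, then $U$ is independent of $v$ over a neighbourhood of $p$ in $M'$.
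\end{Proposition}

\begin{proof}
Choose an analytic chart centred at some $z_0\in F$, and use it for $\B$. For $\A$ use the chart obtained by transporting this one with the diffeomorphism $U(p,v)$, which does not depend on $v$. In these charts $U=\id$ over $p$. By Lemma \ref{lem:conj} and the compactness of $S_pM$, there are $0<r\le1/2$ and a neighbourhood $O$ of $p$ in $M'$ over which $\A$, $\B$ and $U$ take values in $\cO_{2r}$ and $\|U-\id\|\le r/100$. By analytic continuation, \eqref{eq:conj} holds on the complex ball $E_r$.

If $p\in\partial M$, extend $g$ and the coefficients of the two pairs smoothly across the boundary. After shrinking $O$, Theorem \ref{thm:hif} gives integrating factors $\psi_\A,\psi_\B\in C^\infty(SO,\cO_r)$ that are holomorphic in $v$ and within $r/100$ of the identity. Define
\[H:=\psi_\A^{-1}\circ U\circ\psi_\B\in C(SO,\cO_{r/4}),\qquad \|H-\id\|\le3r/100.\]
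For fixed $w\in E_{r/4}$, the function $\psi_\B(w)$ solves the equation for $\B$ along geodesics. By \eqref{eq:conj}, the function $U(\psi_\B(w))=\psi_\A(H(w))$ solves the equation for $\A$. Since $X\psi_\A+\A\circ\psi_\A=0$, this means that $(D\psi_\A)XH=0$. Hence
\[XH=0.\]
Over $O\cap\partial M'$ the map $U$ is independent of $v$. It is smooth there, as we see by taking for $v$ the unit normal. By Lemma \ref{lem:comp}, the restriction of $H$ to these fibres is smooth and holomorphic in $v$.

For $w\in E_{r/4}$ and $\ell\in E^*$, consider the scalar first integral $h=\ell(H(w))$. We check that $h\in C^\infty(SO)$. This is in question only near a point $\xi\in\partial_0SM$. Choose $\chi\in C^\infty(\partial SM)$ with small support, equal to $1$ near $\xi$. Orbits that pass near $\xi$ are short chords over $O$, so $\chi\,(\chi\circ\alpha)\,h$ is a smooth $\alpha$-invariant function on $\partial SM$. By Theorem \ref{thm:known}(a) it extends to a smooth first integral on $SM$, and this extension equals $h$ near $\xi$.

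Lemma \ref{lem:scalar}(b) now shows that $h$ is holomorphic in $v$ over a neighbourhood $O'$ of $p$ that is independent of $w$ and $\ell$. Thus $H$ is holomorphic in $v$ over $O'$. By Lemma \ref{lem:comp}, so is
\[U=\psi_\A\circ H\circ\psi_\B^{-1}\quad\text{on }E_{r/8}.\]
For real $z\in E_{r/8}$ the function $v\mapsto U(x,v)(z)$ is real and has no negative Fourier modes, so it is constant. Hence, for $x\in O'$, the analytic maps $U(x,v)$ and $U(x,v')$ agree on an open subset of $F$. As $F$ is connected, they agree everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set of $x\in M$ over which $U$ depends on $v$ is open. Let $K$ be its closure, which has no isolated points. Since $U=\id$ on $\partial SM$, Proposition \ref{prop:local} shows that $K$ does not meet $\partial M$.

Suppose that $K$ is nonempty. Let $\rho$ be the function from Theorem \ref{thm:known}(b), and let $p$ be a point where $\rho|_K$ is largest. If $d\rho(p)=0$, then $p$ is a strict local minimum of $\rho$ and is therefore isolated in $K$. So $d\rho(p)\ne0$, and $M'=\{\rho\le\rho(p)\}$ is smooth and strictly convex near $p$. The map $U$ is independent of $v$ over $\{\rho>\rho(p)\}$, and by continuity also over $\partial M'$ near $p$. Proposition \ref{prop:local} gives $p\notin K$, a contradiction.

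Hence $U(x,v)=u(x)$ on $SM$. Evaluating $U$ on local unit vector fields transversal to $\partial M$, we see from Lemma \ref{lem:conj} that $u$ is an $F$-analytic gauge transformation. The odd and even parts of \eqref{eq:conj} in $v$ are
\[du+A\circ u=(Du)B,\qquad \Phi\circ u=(Du)\Psi.\]
That is, $(A,\Phi)\cdot u=(B,\Psi)$.
\end{proof}

\section{Infinite dimensional Lie groups}

\subsection{Banach--Lie groups}
Let $G$ be a Banach--Lie group, and let $R_z$ denote right translation by $z$. The scattering data of a $\g$-valued pair are the values $z(0)$ of the solutions of
\[\dot z+dR_z|_e(\A)=0,\qquad z(\tau)=e.\]
A map $u:M\to G$ acts by $\A\mapsto u^{-1}Xu+\mathrm{Ad}_{u^{-1}}\A$.

\begin{proof}[Proof of Corollary \ref{cor:banach}]
Let $F$ be the identity component of $G$ with its canonical analytic structure. We regard elements of $\g$ as right invariant vector fields. In a chart this identification is a bounded linear map $\g\to\cO_r$ for some $r>0$, so smooth $\g$-valued pairs are $F$-analytic. By right invariance, solutions of \eqref{eq:ode} exist along whole geodesics, and the maps $U_\A(x,v)$ and $U_\B(x,v)$ are left translations. Hence equality of the $G$-valued data gives $C_{A,\Phi}=C_{B,\Psi}$ in $\mathrm{Diff}(F)$. The gauge transformation of Theorem \ref{thm:main} is $U_\A\circ U_\B^{-1}$, so it is left translation by a smooth map $u:M\to G$. Equation \eqref{eq:conj} at $z=e$ reads $\B=u^{-1}Xu+\mathrm{Ad}_{u^{-1}}\A$.
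\end{proof}

The linear problem for the attenuated transform is another special case. Let $V$ be a Banach space, and let $(A,\Phi)$ be a pair that is smooth with values in the bounded operators on $V$. For $f\in C^\infty(SM,V)$, let $u^f$ solve $Xu^f+\A u^f=-f$ with $u^f=0$ where $\tau=0$. Put $I_{A,\Phi}f=u^f|_{\partial_+SM}$.

\begin{Corollary}
Let $(M,g)$ be as in Theorem \ref{thm:main}, and let $f$ be the sum of a smooth $V$-valued function and a smooth $V$-valued 1-form on $M$. If $I_{A,\Phi}f=0$, then $f=dq+Aq+\Phi q$ for some $q\in C^\infty(M,V)$ with $q|_{\partial M}=0$.
\end{Corollary}

\begin{proof}
On $F=V$, the vector fields $z\mapsto\A z+f$ and $z\mapsto\A z$ define $F$-analytic pairs. Their conjugacy is $U(z)=z+u^f$, so they have the same transform. By the proof of Theorem \ref{thm:main}, $u^f$ is a smooth function of $x$ alone. Take $q=-u^f$.
\end{proof}

\subsection{Groups of smooth diffeomorphisms}
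We now prove Theorem \ref{thm:counter}. A smooth function of $(\zeta,s)\in\C\times S^1$ is \emph{of Gevrey class $\sigma$ in $s$} if, for each derivative $\partial^\beta$ in $(x_1,x_2)$, the derivatives $\partial^\beta\partial_s^l$ of the function are bounded by $C_\beta C^l\,l!^\sigma$. The class in $z$ is defined in the same way, using analytic charts.

\begin{Lemma}\label{lem:cohen}
Let $\sigma>1$. There are $a,W\in C^\infty(\C\times S^1,\C)$, supported in $\{|\zeta|\le1\}$, of Gevrey class $\sigma$ in $s$ and arbitrarily small in $C^\infty$, such that $W\not\equiv0$ and
\[\bar\partial W=a\,\partial_sW.\]
\end{Lemma}

\begin{proof}
Write $\zeta=e^{t+i\vartheta}$ and $L=\partial_t+i\partial_\vartheta=2\bar\zeta\,\bar\partial$. We solve $LW=b\,\partial_sW$ and put $a=b/(2\bar\zeta)$. As $t$ increases to $0$, the function $W$ will pass through higher and higher Fourier modes in $s$.

Fix $1/\sigma<\kappa<1$ and a large integer $J$. For $j\ge J$ set
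\[n_j=2^j,\qquad d_j=\lceil n_j^\kappa\rceil,\qquad k_J=0,\qquad k_{j+1}=k_j+d_j,\]
\[h_j=j^{-2},\qquad t_j=-4\sum_{i\ge j}h_i,\qquad m_j=t_j+3h_j,\qquad T_j=d_jh_j/4.\]
All constants below are independent of $j$ and $J$. We have $k_{j+1}\le Cd_j$, and $n_j\le T_j^\sigma$ if $J$ is large. The functions
\begin{align*}
W_j&=\exp\big(-d_j+k_j(t-m_j+i\vartheta)+in_js\big),\\
\widetilde W_j&=\exp\big(-d_j+k_{j+1}(t-m_j+i\vartheta)+in_{j+1}s\big)
\end{align*}
are annihilated by $L$. We set $W=b=0$ for $t\ge0$. For $t\le m_J-h_J$ we set $W=W_J=e^{-d_J+in_Js}$ and $b=0$, which is smooth at $\zeta=0$. The remaining intervals are of two kinds.

\emph{Change of mode.} Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-3/4]$ and to $1$ on $[-1/2,\infty)$. On $[m_j-h_j,m_j+h_j]$ put
\[W=\chi_-W_j+\chi_+\widetilde W_j,\qquad \chi_\pm(t)=\chi\big(\pm(t-m_j)/h_j\big).\]
For $|t-m_j|\le h_j/2$ we have $LW=0$, and we set $b=0$. Let $\omega=\widetilde W_j/W_j$. On the left and right remaining parts of the interval, the equation holds with
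\[b=\frac{\chi_+'\,\omega}{in_j(1+2\chi_+\omega)}\qquad\text{and}\qquad b=\frac{\chi_-'\,\omega^{-1}}{in_j(2+\chi_-\omega^{-1})},\]
respectively. Allow $s$ to be complex, with $|\mathrm{Im}\,s|\le T_j/n_j$. Then $|\omega|\le e^{-T_j}$ on the left part and $|\omega^{-1}|\le e^{-T_j}$ on the right part. So $b$ is holomorphic in $s$ on this strip, and
\begin{equation}\label{eq:strip}
|\partial_{t,\vartheta}^\beta b|\le C_\beta\,n_j^{|\beta|}e^{-T_j}.
\end{equation}

\emph{Change of amplitude.} Let $j>J$. On $[t_j,m_j-h_j]$, where $t_j=m_{j-1}+h_{j-1}$, we must pass from $\widetilde W_{j-1}$ to $W_j$. We have $W_j=e^{c_j}\widetilde W_{j-1}$ for a real constant $c_j$ with $|c_j|\le Cd_j$. Put
\[\phi(t)=c_j\,\chi\big((t-t_j)/h_j-1\big),\qquad W=e^{\phi}\,\widetilde W_{j-1},\qquad b=\frac{\phi'}{in_j}.\]
The equation holds, $b$ does not depend on $s$ or $\vartheta$, and
\begin{equation}\label{eq:amp}
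|\partial_t^lb|\le C_l\,j^{2l+2}d_j/n_j.
\end{equation}

\emph{Estimates.} The definitions match near the ends of the intervals, so $W$ and $b$ are smooth for $t<0$. For $t\in[t_j,t_{j+1}]$ and $s$ in the strip above, each exponential used to define $W$ has modulus at most $\exp(-d_j/2+Cd_jh_j)\le e^{-T_j}$. Each derivative in $(t,\vartheta)$ costs at most a constant times $d_jj^2\le n_j$. Thus $W$ also satisfies \eqref{eq:strip} there.

By Cauchy's estimates and $n_j/T_j\le T_j^{\sigma-1}$, a function that satisfies \eqref{eq:strip} has, for real $s$, derivatives $\partial^\beta_{t,\vartheta}\partial_s^l$ bounded by
\[C_\beta\,n_j^{|\beta|}\,l!\,T_j^{(\sigma-1)l}e^{-T_j}\le C_\beta\,n_j^{|\beta|}e^{-T_j/2}\,C^l\,l!^\sigma.\]
The factor $n_j^{|\beta|}e^{-T_j/2}$ and the right side of \eqref{eq:amp} tend to $0$ as $j\to\infty$. Hence $W$ and $b$ are smooth across $t=0$ and of Gevrey class $\sigma$ in $s$. They tend to $0$ in $C^\infty$ as $J\to\infty$.
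\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Inside the given open subset of $M\times F$, choose the product of an interior isothermal chart $\{|\zeta|<2\}$ and an analytically embedded open solid torus in $F$. Let $(s,y)$ be coordinates on the solid torus, with $s\in S^1$ and $y$ in the unit ball of $\R^{\dim F-1}$. Choose nonzero compactly supported real functions $\chi_0(y)$ and $\chi_1(y)$ of Gevrey class $\sigma$, with $\chi_0=1$ near $\supp\chi_1$. Let $\xi=\chi_1(y)\partial_{y_1}$.

Take $a$ and $W$ from Lemma \ref{lem:cohen}, and consider the real 1-form and the vector field
\[\beta_0=\bar a\,d\zeta+a\,d\bar\zeta,\qquad Y=X-\beta_0(v)\,\partial_s\quad\text{on }SM\times S^1.\]
Let $P=e^{\lambda}\mu^{-1}$, which is the function on $SM$ defined by the 1-form $e^{2\lambda}d\bar\zeta$. The formula for $X$ gives $P\,X\zeta=1$ and $XP=2\,\partial\lambda$. Since $\bar\partial W=a\,\partial_sW$, we have $YW=(X\zeta)(\partial W-\bar a\,\partial_sW)$. Therefore
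\[Y(WP^2)=(\partial W-\bar a\,\partial_sW+4W\partial\lambda)\,P.\]
The right side is linear in $v$. So $Q:=\mathrm{Re}(WP^2)$ satisfies
\begin{equation}\label{eq:YQ}
YQ=\beta_1(v)
\end{equation}
for a real 1-form $\beta_1$ on $M$ that depends on $s$ and is supported in $\{|\zeta|\le1\}$. Define
\[A=\beta_0\,\chi_0(y)\,\partial_s,\qquad B=A+\beta_1\,\xi,\]
extended by zero. These connections have the required regularity, size and support.

Let $U(x,v)$ be the diffeomorphism of $F$ given by
\[U(x,v)(s,y)=\big(s,\ \exp(Q(x,v,s)\xi)(y)\big)\]
on the solid torus, and by the identity elsewhere. We claim that $U$ takes solutions for $B$ to solutions for $A$. The set $\{\chi_1(y)\ne0\}$ is invariant under both systems. Outside it, $A=B$ and $U=\id$. Inside it, $\chi_0=1$, so a solution for $B$ satisfies
\[\dot s=-\beta_0(v),\qquad \dot y=-\beta_1(v)\,\xi(y).\]
By \eqref{eq:YQ}, the point $\exp(Q\xi)(y)$ is constant along such a solution. The equation for $s$ is the same for $A$ and $B$, and the claim follows. Since $U=\id$ on $\partial SM$, we obtain $C_{A,0}=C_{B,0}$.

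Finally, suppose that a gauge transformation $u$ takes $A$ to $B$. Then $u$ also takes solutions for $B$ to solutions for $A$, and it equals $\id$ on $\partial M$. Every geodesic reaches $\partial M$, so uniqueness for ordinary differential equations gives $u(x)=U(x,v)$ on $SM$. But $Q$ is not constant in $v$ where $W\ne0$, and $t\mapsto\exp(t\xi)(y)$ is injective when $\chi_1(y)\ne0$. So $U$ depends on $v$, a contradiction.
\end{proof}

\end{document}
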